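\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\fu{\mathfrak u}
\def\fg{\mathfrak g}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\tr{tr}

\begin{document}

\title[Chevalley groups as quotients of Fuchsian groups]{Chevalley groups over polynomial rings as quotients of Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be a cocompact Fuchsian group of Euler characteristic $-\mu$. We prove that the largest $k$ for which $\Delta$ maps onto $\SL(n,\Z[t_1,\ldots,t_k])$ is $(\mu/2+o(1))n^2$. For the $(2,3,7)$ triangle group this is asymptotic to $n^2/84$. The same threshold, $\frac\mu2\dim G$, holds for the elementary spin groups and, once $2$ is inverted, for the elementary symplectic groups. We also obtain the conjecture of Di Martino and Vavilov that the elementary Chevalley groups of large rank over a finitely generated commutative ring are $(2,3)$-generated.
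\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{$(2,3)$-generated} if it is generated by an involution and an element of order three. It is \emph{$(2,3,7)$-generated} if these can be chosen with product of order seven. Let $\Phi$ be a root system of type $A_n$, $B_n$, $C_n$ or $D_n$, and let $G$ be the simply connected Chevalley group of type $\Phi$. For a commutative ring $R$, let $E(\Phi,R)\le G(R)$ be the subgroup generated by the root elements.

\begin{conj}[Di Martino--Vavilov, see \cite{DV94,Va14}]\label{conj}
Let $R\neq 0$ be a finitely generated commutative ring. If the rank of $\Phi$ is large enough then $E(\Phi,R)$ is $(2,3)$-generated.
\end{conj}

One would also like to know how large the rank has to be. A ring with $k$ generators is a quotient of $\Z[t_1,\ldots,t_k]$, so the problem is to find how many variables a given rank can accommodate. It makes sense for every Fuchsian group in place of the modular group. The closest earlier results are the following.
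\begin{enumerate}
\item Tamburini--Wilson--Gavioli, \cite{TWG94}: Conjecture \ref{conj} holds in type $A$.
\item Lucchini--Tamburini--Wilson, \cite{LTW00}: The elementary group $E_n(R)$ over a ring with $k$ generators is $(2,3,7)$-generated for $n\ge 287+84k$. Applied to matrix rings, this allows $k$ to be of order $n^2$ for suitable $n$, with a constant of order $10^{-5}$. Other classical groups over finite fields are treated in \cite{LT99}.
\item Vasilyev, \cite{Va14}: Conjecture \ref{conj} holds in type $C$.
\item Everitt, \cite{Ev00}: Every non-elementary finitely generated Fuchsian group maps onto all large alternating groups.
\end{enumerate}
We know of no earlier proof of the conjecture in types $B$ and $D$, and of no type in which the number of variables had been determined asymptotically.

A cocompact Fuchsian group $\Delta$ has generators $\delta_1,\ldots,\delta_{r+2g}$ and defining relations
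\begin{equation}\label{pres}
\delta_1^{m_1}=\cdots=\delta_r^{m_r}=\delta_1\cdots\delta_r[\delta_{r+1},\delta_{r+2}]\cdots[\delta_{r+2g-1},\delta_{r+2g}]=1,
\end{equation}
where $\mu:=2g-2+\sum_i(1-1/m_i)>0$. Let $N$ be the dimension of the natural module of $G$. We prove:

\begin{thm}\label{main}
Let $\Delta$ be as above, let $A$ be a finitely generated commutative ring and put $R=A[t_1,\ldots,t_k]$.
\begin{enumerate}
\item[(a)] For every $\varepsilon>0$ there exists $n_0=n_0(\Delta,A,\varepsilon)$ such that $\Delta$ maps onto $E(\Phi,R)$ whenever
$$n\ge n_0\quad\text{and}\quad k\le\left(\tfrac\mu2-\varepsilon\right)\dim G.$$
In type $C$ we assume here that $k=0$ or that $2$ is invertible in $A$.
\item[(b)] If there is a ring homomorphism $A\to\C$ and $\Delta$ maps onto $E(\Phi,R)$, then
$$k\le\tfrac\mu2\dim G+\tfrac12rN.$$
\end{enumerate}
\end{thm}

For $n\ge3$ the group $\SL(n,\Z[t_1,\ldots,t_k])$ is generated by elementary matrices \cite{Su77}, and $\mu=1/42$ for the $(2,3,7)$ triangle group. Hence the least $n\ge 3$ for which this group is $(2,3,7)$-generated is $(1+o(1))\sqrt{84k}$.

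A non-elementary finitely generated Fuchsian group which is not cocompact maps onto a cocompact one, by killing large powers of its boundary elements. So the case $k=0$ gives:

\begin{cor}
Let $R$ be a finitely generated commutative ring. Every non-elementary finitely generated Fuchsian group maps onto $E(\Phi,R)$ for all $\Phi$ of large enough rank. In particular, Conjecture \ref{conj} is true.
\end{cor}

For the modular group, the triangle groups $(2,3,m)$ give $(\frac1{12}-o(1))\dim G$ variables, and the proof of (b) gives the upper bound $(\frac16+o(1))\dim G$. We do not determine the constant in this non-cocompact case. Some restriction in type $C$ is needed in (a): if $E(C_n,\Z[t_1,\ldots,t_k])$ has a bounded number of generators then $k\le\log_2n+O(1)$. We check this at the end of the paper.

The space of deformations of a Zariski dense representation of $\Delta$ has dimension at most about $\mu\dim G$ (see \cite{We64,LL13}). The factor $1/2$ appears because a polynomial family is isotropic for Goldman's symplectic form \cite{Go84}. This follows from the homotopy invariance of $K_2$; the connection between Goldman's form and $K_2$ is known from \cite[\S15]{FG06} and \cite{Pa20}. For (a) we construct a block triangular family with almost the permitted number of parameters, and then alter it on a bounded set of coordinates so that its image contains root elements. Combining local alterations which commute with each other is an idea from the joining of coset diagrams and its linear version in \cite{LTW00}. Spreading a few root elements by conjugation and commutators is also a familiar technique; see \cite{TWG94,LTW00,Me17}.

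\section{Proof of Theorem \ref{main}(a)}

Fix $\Delta$, $A$, $\varepsilon$ and the type of $\Phi$. A quantity is \emph{bounded} if it has a bound independent of $n$ and $k$. We always assume that $n$ is large. Commutators are $[x,y]=xyx^{-1}y^{-1}$.

\subsection{Groups which contain root elements}
Let $V=\Z^N$ be the natural module, with its standard basis $(e_i)_{i\in\Omega}$, and put $V_R=V\otimes R$. In types $B,C,D$ the set $\Omega$ consists of $\pm1,\ldots,\pm n$, together with $0$ in type $B$. The invariant form pairs $e_i$ with $e_{-i}$, with value $\pm1$ if $i\ne0$, and we put $\bar i=\{i,-i\}$. In type $A$ we take $0\notin\Omega$ and put $\bar i=\{i\}$.

For non-zero $i,j$ with $\bar i\ne\bar j$, let $x_{ij}(b)$ be the root element which sends $e_j$ to $e_j+be_i$. If $I$ is a union of sets $\bar i$, let $E_I(R)$ be generated by the root subgroups whose root vectors are supported on $I\times I$. The groups attached to disjoint sets commute in $E(\Phi,R)$.

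Let $\bar E$ be the image of $E(\Phi,R)$ in $\SL(V_R)$. For $i\ne0$, let $V^i$ be the $R$-span of the $e_j$ with $j\notin\bar i$, and let $T^i\le\bar E$ be generated by the root subgroups which move $e_i$. For $u\in T^i$ let $v(u)$ be the $V^i$-component of $ue_i$. In type $A$ the element $u$ fixes $V^i$ pointwise. In the other types it fixes $e_{-i}$, and
$$ue_i\in e_i+v(u)+Re_{-i},\qquad uw=w\pm\langle v(u),w\rangle e_{-i}\quad(w\in V^i).$$
The map $v:T^i\to V^i$ is an epimorphism. Its kernel is a long root subgroup in type $C$ and is trivial otherwise. If $i,l,l'$ are non-zero and $\bar i,\bar l,\bar{l'}$ are distinct, then
\begin{equation}\label{comm}
u\in T^i,\ v(u)=be_l\quad\Longrightarrow\quad[x_{l'l}(1),u]=x_{l'i}(b).
\end{equation}
Call $f\in\bar E$ \emph{trivial at $i$} if it fixes $e_j$ for $j\in\bar i$ and preserves $V^i$. Such an $f$ normalizes $T^i$, and $v(fuf^{-1})=fv(u)$.

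\begin{lem}\label{extract}
Suppose that $E_I(\Z)\le\Lambda\le\bar E$, where $0\notin I$ and $|I|\ge12$. Then $B=\{b\in R\mid x_{ij}(b)\in\Lambda\}$ is a subring independent of $i,j\in I$, and
$$M=v(\Lambda\cap T^i)\oplus\bigoplus_{j\in\bar i}Be_j$$
is a $B$-submodule of $V_R$ independent of $i\in I$. It is invariant under $E_I(\Z)$ and under every element of $\Lambda$ which is trivial at some $i\in I$. Moreover $\langle M,M^*\rangle\subseteq B$. Here $M^*=M$ in types $B,C,D$, while in type $A$ we define $M^*\subseteq V_R^*$ like $M$, using the contragredient action.
\end{lem}

\begin{proof}
The statement about $B$ follows from conjugation by monomial elements of $E_I(\Z)$ and the commutator relations. The group $M^i=v(\Lambda\cap T^i)$ is invariant under $E_{I\setminus\bar i}(\Z)$. The $\Z$-span of the latter contains all the matrix units on $I\setminus\bar i$, because $(x_{l''l'}(1)-1)(x_{l'l}(1)-1)$ is the $(l'',l)$ matrix unit when $\bar l,\bar{l'},\bar{l''}$ are distinct. Together with \eqref{comm} this gives
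$$M^i=M_0\oplus\bigoplus_{j\in I\setminus\bar i}Be_j,$$
where $M_0$ is supported outside $I$. Conjugation by monomial elements shows that $M_0$ does not depend on $i$. Hence $M$ does not depend on $i$, and the invariance statements follow.

Let $w,w'\in M_0$ and $b\in B$. Choose $u\in\Lambda\cap T^i$ with $v(u)=w$, and choose $j\in I\setminus\bar i$. Then $u$ is trivial at $j$, so it preserves $M^j$. Applying $u$ to $be_i$ gives $bw\in M_0$. In types $B,C,D$, applying $u$ to $w'$ gives $\langle w,w'\rangle\in B$. In type $A$, apply instead the element $1-e_i\otimes\varphi\in\Lambda$, where $\varphi\in M_0^*$.
\end{proof}

\subsection{A surface subgroup}
Nothing in this subsection depends on $n$. Choose $s\ge2$ with $\frac\mu2(1-\frac1s)^2>\frac\mu2-\varepsilon$. Choose $\kappa$ such that $E(\Psi,A)$ has $\kappa$ generators for every classical $\Psi$ of rank at least $4$. This is possible because $E(\Psi,A)$ is generated by the finitely generated elementary group of the same type and rank $4$, together with the image of a special linear group over $\Z$, which has two generators.

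The group $\Delta$ is residually finite, has trivial center, and has finitely many conjugacy classes of torsion elements. So it has a torsion-free normal subgroup $\Pi$ of finite index and of genus $g'\ge\kappa+s+2$ such that no non-trivial torsion element has central image in $Q=\Delta/\Pi$. Fix representatives $\tilde q\in\Delta$ for $q\in Q$, with $\tilde1=1$. For a homomorphism $\chi$ defined on $\Pi$, put $\chi^q(\pi)=\chi(\tilde q^{-1}\pi\tilde q)$.

\begin{lem}\label{chars}
There is an epimorphism $\chi=(\chi_0,\ldots,\chi_s):\Pi\to\Z^{s+1}$ such that $\chi_0^q,\chi_a^q,\chi_0^{q'},\chi_b^{q'}$ are linearly independent whenever $q\ne q'$ and $1\le a,b\le s$.
\end{lem}

\begin{proof}
The group $Q$ acts faithfully and symplectically on $H=H^1(\Pi,\C)$. An element acting as $-1$ would be central. By the Lefschetz formula it would also have a fixed point on the surface, and so it would come from a torsion element. Thus no $q\ne1$ acts as $\pm1$.

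An eigenspace of $q\ne1$ is therefore either isotropic or a proper symplectic subspace, so it has codimension at least $2$. Hence there are independent eigenvectors $v_1,\ldots,v_4$ such that $v_1,v_2$ have different eigenvalues and so do $v_3,v_4$. Then $v_1+v_2$, $v_3+v_4$ and their images under $q$ are independent. Each of the required conditions thus defines a non-empty Zariski open subset of $H^{s+1}$. The epimorphisms $\Pi\to\Z^{s+1}$ form a Zariski dense orbit of $\SL(2g',\Z)$ in $H^{s+1}$, so one of them satisfies all the conditions.
\end{proof}

The group $\Sp(2g',\Z)$ is transitive on primitive vectors, and its elements are induced by homeomorphisms of the surface. Treating $\chi_0,\ldots,\chi_s$ one at a time, we find standard generators $\pi_1,\ldots,\pi_{2g'}$ of $\Pi$, with defining relation $\prod_\nu[\pi_{2\nu-1},\pi_{2\nu}]=1$, such that
\begin{equation}\label{handles}
\chi(\pi_1)=\cdots=\chi(\pi_{2\kappa+2})=0.
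\end{equation}

Choose $D\ge1$ such that the image of each of the maps $(\chi_0^q,\chi_a^q,\chi_0^{q'},\chi_b^{q'})$ in Lemma \ref{chars} contains $D\Z^4$. Put $d=6D$, and let $J\in\SL(d,\Z)$ be the direct sum of two companion matrices of $X^{3D}-X^D-1$. Then
\begin{equation}\label{units}
J^D-1,\quad J-1\quad\text{and}\quad J\otimes J-1\quad\text{are invertible over }\Z.
\end{equation}
Indeed, the eigenvalues of $J^D$ are the roots $\theta,\theta',\theta''$ of $X^3-X-1$. This polynomial takes the value $-1$ at $0,1,-1$. So $\theta-1$, $\theta^2-1$ and $\theta\theta'-1=(1-\theta'')/\theta''$ are units. Hence $J^D-1$ and $(J\otimes J)^D-1$ are invertible, and so are their factors $J-1$ and $J\otimes J-1$.

\subsection{A block diagonal representation}
Let $\ell$ be the largest integer with $N-2s|Q|d\ell>d$. For $1\le a\le s$ let $W_a=\Z^d\otimes\Z[\Z/\ell]$, where $\pi\in\Pi$ acts by $J^{\chi_a(\pi)}$ on the first factor and by translation by $\chi_0(\pi)$ on the second. Let $V_a=\bigoplus_q\tilde qW_a$ be the induced $\Delta$-module, and let $W_{-a}$ and $V_{-a}$ be the duals. Let $W_0=V_0$ be the trivial module of rank $N-2s|Q|d\ell$; this rank is bounded. Identify
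$$V=V_{-s}\oplus\cdots\oplus V_s,$$
matching the standard bases. In types $B,C,D$ we do this so that the form gives the duality between $V_a$ and $V_{-a}$. As $d$ is even, $\Delta$ acts on each $V_a$ with determinant $1$. We obtain a homomorphism
$$\rho_0:\Delta\to\prod_{a>0}\SL(V_a)\to E(\Phi,\Z),$$
and $\rho_0(\Pi)$ is abelian. We let $\Delta$ act on matrices and on $E(\Phi,R)$ by conjugation through $\rho_0$.

The summands $\tilde q(\Z^d\otimes p)$ of $V_a$, and the dual summands of $V_{-a}$, are called \emph{cells}. They have \emph{label} $q$ and \emph{position} $p\in\Z/\ell$. We regard $V_0$ as one more cell, with no label or position. Let $\Omega_L$ be the set of indices in the cells with positions $-L,\ldots,L$.

A fixed $\delta\in\Delta$ permutes the cells and changes positions by a bounded amount. If $I$ indexes a set of cells closed under duality, then $\delta$ carries $E_I(R)$ to $E_{\delta I}(R)$. This holds because $\rho_0(\delta)$ is a product of a permutation and of elementary matrices each involving only one cell and its dual.

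\begin{lem}\label{noinv}
There is a finite set $Z\subset\Pi$, independent of $n$, with the following property. For all $a\ne b$ and $q,q'\in Q$, some $z\in Z$ stabilizes every cell of $\tilde qW_a$ and of $\tilde q'W_b$, and $z-1$ is invertible on $\Hom(\tilde qW_a,\tilde q'W_b)$.

Consequently, $H^0(\Delta,\Hom(V_a,V_b)\otimes X)=0$ for every abelian group $X$, and $H^1(\Delta,\Hom(V_a,V_b))$ is torsion-free.
\end{lem}

\begin{proof}
If $q=q'$ and $a=-b$, take $z$ with $\chi_0^q(z)=0$ and $\chi_{|b|}^q(z)=1$. On each pair of cells it acts as $J\otimes J$ or its contragredient. In all other cases, the surjectivity of $\chi$ or the choice of $D$ gives a $z$ which acts trivially on one of the two modules, and as $J^D$ or its contragredient on each cell of the other. Now apply \eqref{units}. The vanishing of $H^0$ is immediate, and the statement about $H^1$ follows by taking $X$ finite cyclic.
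\end{proof}

A root has \emph{degree} $j$ if its root vector maps each $V_a$ into $V_{a+j}$. For $j\ge1$, let $\fu_j$ be the $\Z$-span of the root vectors of degree $j$, and let $U_j\le E(\Phi,R)$ be generated by the root subgroups of degree at least $j$. The $U_j$ form a central series of $U_1$, with $U_{2s+1}=1$ and $U_j/U_{j+1}=\fu_j\otimes R$. The lattice $\fu_j$ is a direct sum of \emph{pieces}, each spanned by the root vectors joining a given pair of cells, and $\Delta$ permutes the pieces. By Lemma \ref{noinv}, each piece is preserved by some $z\in Z$ for which $z-1$ is invertible on it.

Call a pair $(a,b)$ \emph{good} if $a,b\ne0$, $b-a\ge2$, and $a+b\ne0$ in type $A$ or $a+b>0$ in the other types. For a good pair let $\fu_{ab}$ be the sum of the pieces joining $V_a$ to $V_b$. Projection to the block $\Hom(V_a,V_b)$ is an isomorphism on $\fu_{ab}$, and it kills $\fu_{a'b'}$ for all the other good pairs. There are $2(s-1)^2$ good pairs in type $A$ and $(s-1)^2$ otherwise. Hence
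\begin{equation}\label{count}
\sum_{(a,b)\text{ good}}\operatorname{rank}\fu_{ab}=\tfrac12\left(1-\tfrac1s\right)^2\dim G+O(n).
\end{equation}

We will twice use induction of cocycles. Suppose $K$ is a $\Pi$-invariant subgroup of a group with a $\Delta$-action, and the translates $\tilde qK$ for distinct $q$ commute. Then a cocycle $f:\Pi\to K$ gives a cocycle of $\Delta$,
\begin{equation}\label{ind}
\hat f(\delta)=\prod_{q\in Q}\tilde q\cdot f\big(\tilde q^{-1}\,\delta\,\widetilde{\delta^{-1}q}\big).
\end{equation}

\subsection{A block triangular deformation}
We first link consecutive blocks. Let $K\subseteq\fu_1$ be the sum of the pieces which involve only $V_0$ and cells of label $1$. Choose $y\in K$, involving only positions at bounded distance from $\ell/2$, such that
\begin{equation}\label{link}
yW_{-1}=V_0,\qquad yW_a\text{ contains a cell of }W_{a+1}\quad(-s\le a<s,\ a\ne-1).
\end{equation}
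In type $A$ we require the same for the action of $y$ on $V^*$. A sum of root vectors will do. For $a\ge1$ match a cell of $W_a$ with a cell of $W_{a+1}$. Match the basis of $V_0$ with distinct basis vectors of $W_1$, so that $d$ of them, none matched with $e_0$, fill a cell. Use the dual matchings on the negative side.

Choose $z_0\in\Pi$ with $\chi_a(z_0)=0$ for even $a$ and $\chi_a(z_0)=1$ for odd $a$. Then $z_0-1$ is invertible on each piece of $K$. By \eqref{handles} there is a cocycle $\Pi\to K$ which sends $\pi_{2\kappa+2}$ to $(z_0-1)^{-1}y$ and the other generators to $0$. Let $c:\Delta\to\fu_1$ be the induced cocycle. For $w_0=[z_0,\pi_{2\kappa+2}]$ we have
\begin{equation}\label{w0}
\rho_0(w_0)=1,\qquad c(w_0)\in y+\textstyle\sum_{q\ne1}\tilde qK.
\end{equation}

\begin{prop}\label{triang}
Fix $L$. If $n$ is large and $k\le(\frac\mu2-\varepsilon)\dim G$, there is a homomorphism $\rho':\Delta\to E(\Phi,R)$ of the form $\rho'(\delta)=h'(\delta)\rho_0(\delta)$, with $h'(\delta)\in U_1$, which has the following properties. Write the matrix of $h'$ as $1+\gamma_1+\gamma_2+\cdots$, where $\gamma_j$ has degree $j$.
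\begin{enumerate}
\item $h'(\delta_i)\in E_{\Omega\setminus\Omega_L}(R)$ for all $i$, and $\gamma_1=c$.
\item To each $t_\nu$ are attached a good pair $(a,b)$ and a cocycle $c_\nu:\Delta\to\fu_{ab}$. The classes of the cocycles attached to a given pair form part of a basis of $H^1(\Delta,\fu_{ab})$.
\item Put $\deg t_\nu=b-a$. The entries of $\gamma_j-\sum_{\deg t_\nu=j}t_\nu c_\nu$ are integer polynomials in the variables of degree less than $j$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $A=\Z$. For a tuple $(u_i)$ in $U_1$, put $X_i=u_i\rho_0(\delta_i)u_i^{-1}$ for $i\le r$ and $X_i=u_i\rho_0(\delta_i)$ for $i>r$. The $X_i$ satisfy the torsion relations in \eqref{pres}. Call the value of the long relator the \emph{defect}.

Suppose that the defect lies in $U_j$. Multiply the $u_i$ on the left by elements of $U_j$ with classes $\xi_i\in\fu_j\otimes R$. The class of the defect in $\fu_j\otimes R$ changes by
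$$\partial\xi=\sum_i(1-\eta_i)\zeta_i\xi_i,$$
where $\eta_i,\zeta_i\in\Delta$ depend only on the presentation. Explicitly, let $p$ be the part of the relator preceding a given factor. A factor $\delta_i$ contributes $(\eta,\zeta)=(p\delta_ip^{-1},p)$. A factor $[\alpha,\beta]$ contributes $(p\alpha\beta\alpha^{-1}p^{-1},p)$ and $(p[\alpha,\beta]\alpha^{-1}p^{-1},p\alpha)$. Since $[\alpha,\beta]\alpha^{-1}$ is the conjugate of $\alpha^{-1}$ by $\alpha\beta\alpha^{-1}$, induction along the relator shows that the $\eta_i$ generate $\Delta$.

It follows that $z-1\in\sum_i(1-\eta_i)\Z\Delta$ for each $z\in Z$. Every element of a piece $P$ lies in $(z-1)P$ for some $z\in Z$. So it equals $\partial\xi$ for some $\xi$ supported on the translates of $P$ by a fixed finite subset of $\Delta$. Also, the defect is a product of translates of the $u_i^{\pm1}$ by fixed elements. We conclude that there is a bounded $C$ with the following property.

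\smallskip
$(*)$ \emph{If the $u_i$ lie in $E_{\Omega\setminus\Omega_{L'}}(R)$ and the defect lies in $U_j$, then multiplying the $u_i$ by suitable elements of $U_j\cap E_{\Omega\setminus\Omega_{L'-C}}(R)$ moves the defect into $U_{j+1}$. No new variables are needed for this.}
\smallskip

Enlarge $C$ so that each $\delta_i$ changes positions by at most $C$, and put $L_1=L+(2s+1)C$.

An element $\xi\in\ker\partial$ defines the cocycle with values $(1-\delta_i)\xi_i$ for $i\le r$ and $\xi_i$ for $i>r$. If the coefficient module is free over each $\Z\langle\delta_i\rangle$, $i\le r$, then every cocycle arises in this way. The groups $\langle\delta_i\rangle$ permute the pieces of $\bigoplus_q\tilde qK$ freely, and the $c(\delta_i)$ involve only positions near $\ell/2$. So $c$ comes from a tuple $\xi^c$ supported outside $\Omega_{L_1}$.

For a good pair, $\fu_{ab}$ is induced from the $\Pi$-module $\Hom(W_a,V_b)$, so it is free over each $\Z\langle\delta_i\rangle$, $i\le r$. By Shapiro's lemma and the equality $2g'-2=\mu|Q|$, the free abelian group $H^1(\Delta,\fu_{ab})$ has rank at least $\mu\operatorname{rank}\fu_{ab}$. Requiring $\xi$ to be supported outside $\Omega_{L_1}$ means that $O(n)$ of its coordinates vanish. The classes of such $\xi\in\ker\partial$ therefore form a subgroup of $H^1(\Delta,\fu_{ab})$ whose quotient has $O(n)$ generators. By the elementary divisor theorem, this subgroup contains all but $O(n)$ members of some basis. By \eqref{count} and the choice of $s$, we can choose $c_1,\ldots,c_k$ as in (2), coming from tuples $\xi^1,\ldots,\xi^k$ supported outside $\Omega_{L_1}$.

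Start with integral lifts $u_i$ of $\xi^c$; their defect lies in $U_2$. For $j=2,\ldots,2s$, first apply $(*)$, and then multiply by lifts of $\sum_{\deg t_\nu=j}t_\nu\xi^\nu$. All lifts are taken to be products of the corresponding root elements. The second operation keeps the defect in $U_{j+1}$ and adds $\sum_{\deg t_\nu=j}t_\nu c_\nu$ to $\gamma_j$. Later steps do not change $\gamma_1,\ldots,\gamma_j$. At the end the defect is trivial, and $\rho'(\delta_i)=X_i$ is the required homomorphism.
\end{proof}

\subsection{Inserting root elements}
Let $I_q(p)$ be the set of indices in the cells of $\tilde qW_s\oplus\tilde qW_{-s}$ with positions $-p,\ldots,p$. Choose generators $f_1,\ldots,f_\kappa$ of $E_{I_1(1)}(A)$, independently of $n$. By \eqref{handles} there is a cocycle $f$ of $\Pi$, with values in the elementary group over $A$ on $W_s\oplus W_{-s}$, such that $f(\pi_{2\nu})=f_\nu$ for $\nu\le\kappa$ and $f$ is trivial on the other generators. Let $h=\hat f$, as in \eqref{ind}. For a fixed $\delta$, the element $h(\delta)$ lies in $\prod_qE_{I_q(p)}(A)$ with $p$ bounded.

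Take $\rho'$ from Proposition \ref{triang} and define
$$\rho(\delta_i)=h(\delta_i)h'(\delta_i)\rho_0(\delta_i).$$
Evaluate a fixed word $w$ on these elements and move the factors $\rho_0(\delta_i)^{\pm1}$ to the right. What remains is a product of translates of the $h(\delta_i)^{\pm1}$ and the $h'(\delta_i)^{\pm1}$ by prefixes of $w$. If $L$ is large in terms of $w$, translates of the first kind have supports disjoint from those of the second kind, so they commute with them. Thus
\begin{equation}\label{short}
\rho(w)=h(w)\rho'(w)\quad\text{if $L$ is large in terms of the word $w$.}
\end{equation}
Applying this to the relators, we see that $\rho:\Delta\to E(\Phi,R)$ is a homomorphism for large $L$.

We will show that $\rho$ is onto. Since $E(\Phi,R)$ is a perfect central extension of $\bar E$, it suffices to show that the image $\Lambda$ of $\rho(\Delta)$ in $\bar E$ is all of $\bar E$. From now on we work with matrices.

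Let $S$ be the set of all the $\delta_i$ and $\pi_\nu$. Choose a bounded $p\ge1$ such that each $w\in S$ changes positions by at most $p$ and satisfies $h(w)\in\prod_qE_{I_q(p)}(A)$. Write $I_q=I_q(p)$.

\begin{prop}\label{gadget}
For a large enough bounded $L$ and all large $n$, the group $\Lambda$ contains $\rho'(\Delta)$ and every $E_{I_q}(A)$.
\end{prop}

\begin{proof}
Replace $\Z/\ell$ by $\Z$ in the definition of $W_s\oplus W_{-s}$, using finitely supported vectors. Let $E_\infty$ be the union of the groups $E_{I_1(p')}(A)$, $p'\ge1$; it is perfect. Translation and $J$ give an action of $\Z^2$ on $E_\infty$. The formulas defining $f$ give a homomorphism
$$\sigma:\Pi\to E_\infty\rtimes\Z^2,\qquad\sigma(\pi)=f(\pi)\cdot(\chi_0(\pi),\chi_s(\pi)),$$
which does not depend on $n$. Its image contains $\Z^2$ and the $f_\nu$, so it is onto.

Let $q\ne1$. We claim that the normal subgroup $\sigma(\ker\sigma^q)$ contains $E_\infty$. If $\chi_0$ vanished on $\ker\sigma^q$, it would factor through the abelianization $\Z^2$ of $\sigma^q(\Pi)$. It would then be a combination of $\chi_0^q$ and $\chi_s^q$, contrary to Lemma \ref{chars}. So $\sigma(\ker\sigma^q)$ contains an element $x$ with non-zero translation part. If $Y$ is a distant enough translate of $E_{I_1(1)}(A)$, then $x^3Yx^{-3}$ commutes with $Y$. Hence the perfect group $Y$ has abelian, and so trivial, image modulo $\sigma(\ker\sigma^q)$. The translates of $Y$ generate $E_\infty$, which proves the claim.

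If two normal subgroups of $\Pi$ have $\sigma$-images containing $E_\infty$, then so does their commutator subgroup. Therefore the $\sigma$-image of
$$\Pi^{(2s+1)}\cap\bigcap_{q\ne1}\ker\sigma^q$$
contains $E_\infty$, where $\Pi^{(j)}$ denotes the derived series. Choose finitely many $w$ in this intersection whose images generate $E_{I_1}(A)$. They do not depend on $n$ or $L$.

For large $n$, the positions which occur in computing $h(\tilde qw\tilde q^{-1})$ do not wrap around $\Z/\ell$. So \eqref{ind} shows that $h(\tilde qw\tilde q^{-1})$ is the copy of $\sigma(w)$ in $E_{I_q}(A)$. On the other hand $\rho'(\tilde qw\tilde q^{-1})=1$, since $\rho'(\Pi)$ is solvable of derived length at most $2s+1$. By \eqref{short}, $\Lambda$ contains $E_{I_q}(A)$ once $L$ is large. Then it contains the $h(\delta_i)$, and hence the $\rho'(\delta_i)$.
\end{proof}

Fix such an $L$, so large that also $h'(w)\in E_{\Omega\setminus\Omega_p}(R)$ for all $w\in S$.

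\subsection{The image is everything}
Apply Lemma \ref{extract} to $\Lambda$ and $I_1$. We obtain a ring $B\supseteq A$ and modules $M$ and $M^*$. Put $F_a=\bigoplus_{b\ge a}V_b\otimes R$, and let $\gr_aM\subseteq V_a\otimes R$ be the projection of $M\cap F_a$. In type $A$, Steps 1 and 2 are carried out for $M^*$ as well, in the same way.

\medskip
\noindent\emph{Step 1: $V_s\subseteq M$.} Let $i$ be an index in the cell of $W_s$ at position $0$, and let $w$ be one of the $\pi_\nu$. Some $x\in E_{I_1}(\Z)$ permutes the cells and agrees with $\rho_0(w)$ on this cell and its dual. Then $x^{-1}\rho'(w)\in\Lambda$ is trivial at $i$. By Lemma \ref{extract}, $M$ is invariant under $\rho'(\Pi)$. Hence each $\gr_aM$ is a $\Pi$-module. Applying $\rho'(w)-1$, we also get
$$c(w)\gr_aM\subseteq\gr_{a+1}M\qquad(w\in\Pi\cap\ker\rho_0).$$

The module $M$ contains a cell of $W_{-s}$, and every cell of $W_a$ generates $W_a$ over $\Pi$. By \eqref{link} and \eqref{w0} we get successively $W_a\subseteq\gr_aM$ for $a=-s,\ldots,0$. Next, $\gr_1M$ contains $c(w_0)V_0$, whose projection to $W_1$ contains a cell. For $q\ne1$ choose $z_q\in\Pi$ which acts trivially on $\tilde qW_1$ and as $J^D$ on each cell of $W_1$. Applying $\prod_{q\ne1}(z_q-1)$ shows that $\gr_1M$ contains a cell of $W_1$. Continuing as before, we get $W_a\subseteq\gr_aM$ for all $a>0$.

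Now start again from $V_0=\tilde qV_0$, and use $\tilde qw_0\tilde q^{-1}$ in place of $w_0$. Since $c(\tilde qw_0\tilde q^{-1})=\tilde q\cdot c(w_0)$, the same argument gives $\tilde qW_a\subseteq\gr_aM$ for all $a>0$ and all $q$. In particular $V_s\subseteq\gr_sM\subseteq M$.

\medskip
\noindent\emph{Step 2: $M$ is $\rho'(\Delta)$-invariant, and $V_a\otimes B\subseteq\gr_aM$, with equality for $a\ne0$.} By Step 1, Proposition \ref{gadget} and \eqref{comm}, the group $\Lambda$ contains $x_{li}(1)$ for all $i\in I_1$ and $l\in I_q$, $q\ne1$. It also contains $x_{il}(1)$. In types $B,C,D$ this element is $x_{-l,-i}(\pm1)$, and in type $A$ we use $M^*$. So $E_I(\Z)\le\Lambda$ for $I=\bigcup_qI_q$.

Replacing $I_1$ by $I$ does not change $B$ or $M$. The first argument of Step 1 now applies to the generators $\delta_i$, so $M$ is invariant under $\rho'(\Delta)$. Thus $\gr_aM$ is a $\Delta$-invariant $B$-module containing $W_a$, and it contains $V_a\otimes B$. For $a\ne0$, pair an element of $M\cap F_a$ with elements of $M^*$ whose leading terms form the dual basis of $V_a$. As $\langle M,M^*\rangle\subseteq B$, we get $\gr_aM=V_a\otimes B$.

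\medskip
\noindent\emph{Step 3: $B=R$.} We prove the following by induction on $j\ge1$: the variables of degree less than $j$ lie in $B$, and every basis vector $e$ of every $V_a$ has a lift $\lambda(e)\in M\cap(e+F_{a+j})$. For $j=1$ this is Step 2.

Assume it for $j$. Extend $\lambda$ to a $B$-linear map $V\otimes B\to M$, and let $\eta$ be its part of degree $j$. The matrices $\gamma_1,\ldots,\gamma_{j-1}$ have entries in $B$. For $v\in V_a$ and $\delta\in\Delta$, the vector
$$\rho'(\delta)\lambda\big(\rho_0(\delta)^{-1}v\big)-\lambda\big(v+\gamma_1(\delta)v+\cdots+\gamma_{j-1}(\delta)v\big)$$
lies in $M\cap F_{a+j}$, and its leading term is $(\gamma_j(\delta)+\delta\cdot\eta-\eta)v$. By Proposition \ref{triang}(3),
\begin{equation}\label{cob}
\Big(\sum_{\deg t_\nu=j}t_\nu c_\nu(\delta)+\delta\cdot\eta-\eta\Big)V_a\subseteq\gr_{a+j}M.
\end{equation}

Let $(a,b)$ be a good pair with $b-a=j$. Then \eqref{cob} says that a certain cocycle with values in $\fu_{ab}\otimes(R/B)$ vanishes. Record cocycles by their values on the $\delta_i$, so that $Z^1(\Delta,\fu_{ab})$ is a direct summand of $\fu_{ab}^{r+2g}$. By Lemma \ref{noinv} and Proposition \ref{triang}(2), the $c_\nu$ attached to $(a,b)$, together with the coboundaries of a basis of $\fu_{ab}$, form part of a basis of this lattice. Their coefficients in $R/B$ must therefore vanish. Hence all the variables of degree $j$ lie in $B$.

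Now \eqref{cob} says that, for every $a$, the map $V_a\to(V_{a+j}\otimes R)/\gr_{a+j}M$ induced by $\eta$ is $\Delta$-equivariant. Its target is $V_{a+j}\otimes(R/B)$ if $a+j\ne0$, and is a trivial module if $a+j=0$. By Lemma \ref{noinv} the map is zero. So we can subtract an element of $M\cap F_{a+j}$ from each $\lambda(e)$ to get a lift in $e+F_{a+j+1}$. This completes the induction, and $B=R$.

\medskip
Steps 2 and 3 give $M=V_R$, and also $M^*=V_R^*$ in type $A$. Thus $v(\Lambda\cap T^i)=V^i$ for $i\in I$. In type $C$, the group $\Lambda$ also contains the kernel of $v$. If $k=0$ this follows from $E_{I_q}(A)\le\Lambda$. If $2$ is invertible, it holds because $[u,u']$ is the long root element with parameter $\pm2\langle v(u),v(u')\rangle$ for $u,u'\in T^i$. So $\Lambda$ contains the groups $T^i$, $i\in I$, and in type $A$ their transposes as well. These generate $\bar E$. \qed

\section{Proof of Theorem \ref{main}(b)}

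For a ring $S$ let $E(S)$ be the stable elementary linear group. It is perfect and $H_2(E(S),\Z)=K_2(S)$, so $H^2(E(S),\C)=\Hom(K_2(S),\C)$. Put $S=\C[t_1,\ldots,t_k]$. By Quillen's homotopy invariance theorem \cite{Qu73}, $K_2(\C)\to K_2(S)$ is an isomorphism. Hence the restriction map $H^2(E(S),\C)\to H^2(E(\C),\C)$ is injective.

For $x\in E(S)$ let $x_0$ be its value at $t=0$, and put
$$c_\nu(x)=\frac{\partial x}{\partial t_\nu}\Big|_{t=0}\,x_0^{-1}.$$
This is a cocycle with values in the finitary complex matrices. The cup product
$$\omega_{\nu\nu'}(x,x')=\tr\big(c_\nu(x)\,x_0\,c_{\nu'}(x')\,x_0^{-1}\big)$$
is a $2$-cocycle with trivial coefficients. It vanishes on $E(\C)$, so its class is zero.

An epimorphism $\Delta\to E(\Phi,R)$, followed by $A\to\C$ and the natural representation, gives a homomorphism $\rho:\Delta\to\SL(N,S)\le E(S)$. Let $\Delta$ act on $\fg=\operatorname{Lie}G(\C)$ through the value of $\rho$ at $t=0$. The $c_\nu\circ\rho$ are cocycles with values in $\fg$.

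For each $\nu$, some $\delta\in\Delta$ maps to a root element with parameter $t_\nu$. This $\delta$ acts trivially on $\fg$, so all coboundaries vanish on it, while $c_{\nu'}(\rho(\delta))\ne0$ exactly when $\nu'=\nu$. Thus the classes of the $c_\nu\circ\rho$ span a $k$-dimensional subspace of $H^1(\Delta,\fg)$. Since the classes of the $\omega_{\nu\nu'}$ vanish, this subspace is isotropic for the pairing
$$H^1(\Delta,\fg)\times H^1(\Delta,\fg)\to H^2(\Delta,\C)=\C$$
given by the trace form. The pairing is non-degenerate, by Poincar\'e duality for a normal surface subgroup of finite index and passage to invariants. Therefore $2k\le\dim H^1(\Delta,\fg)$.

The image of $\Delta$ at $t=0$ contains the integral root elements, so $\fg^\Delta=0$. Weil's formula \cite{We64} then reads
$$\dim H^1(\Delta,\fg)=(2g-2)\dim\fg+\sum_{i=1}^r\big(\dim\fg-\dim\fg^{\delta_i}\big).$$
The element $\delta_i$ has at most $m_i$ eigenvalues on $\C^N$, so its centralizer in the matrix algebra has dimension at least $N^2/m_i$. In types $B,C,D$ the matrix algebra is $\operatorname{Sym}^2\C^N\oplus\bigwedge^2\C^N$. One summand is $\fg$, and the dimensions of the fixed spaces in the two summands differ by at most $N$. In all types we get $\dim\fg^{\delta_i}\ge(\dim\fg)/m_i-N$. Hence $2k\le\mu\dim G+rN$. \qed

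\medskip
For the modular group, the same count without the pairing gives $k\le\dim H^1\le\frac16\dim G+2N$, as stated in the introduction.

Finally, we justify the restriction in type $C$. Suppose that $E(C_n,\Z[t_1,\ldots,t_k])$ has $b$ generators, and reduce to $S=\mathbb F_2[t_1,\ldots,t_k]$. Let $S^2$ be the subring of squares and put $\phi(v)=\sum_{i>0}v_iv_{-i}$. For symplectic $x$, the map $v\mapsto\phi(xv)-\phi(v)$ is additive and Frobenius-semilinear. Let $X$ be the $S^2$-module spanned by the $2nb$ elements $\phi(xe_i)$, where $x$ runs over the generators. Then the whole group preserves $\phi$ modulo $X$. The long root elements show that $X=S$, which is free of rank $2^k$ over $S^2$. Thus $2^k\le2nb$.

\end{document}
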